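\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Symplectic $4$-Manifolds from Stein Pieces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed oriented $4$-manifold is symplectic if and only if it
contains a smoothly embedded surface, of positive self-intersection and genus
$g\ge 2$, whose exterior is Stein. No compatibility between the surface and the
Stein structure is assumed. Self-intersection zero also suffices, except in
$\#^g S^1\times S^3$. Furthermore, two Stein domains glued along a fibered
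hyperbolic $3$-manifold, with their orientations agreeing, form a symplectic
manifold whenever their first Chern classes are extremal on the fiber. The new
tool is a collar which turns a convex boundary into a flat one.
\end{abstract}

\maketitle

\section{Introduction}

We begin with the terminology needed for the statements. Manifolds are smooth,
connected and oriented. Symplectic forms and contact structures are positive
with respect to the orientation, and contact structures are cooriented. The
\emph{exterior} of a closed surface in a $4$-manifold is the complement of an
open tubular neighborhood.

\begin{defn}
A \emph{convex domain} is a compact symplectic $4$-manifold $(W,\omega)$ with
nonempty connected boundary, together with a primitive $\lambda$ of $\omega$
near $\partial W$ which restricts to a contact form on $\partial W$. It is
\emph{Liouville} if $\lambda$ extends to a primitive on all of $W$. We call a
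compact $4$-manifold \emph{Stein} if it carries the structure of a Stein domain
inducing its orientation. Stein domains are Liouville.
\end{defn}

These are our main results.

\begin{thm}\label{main1}
A closed $4$-manifold $X$ is symplectic if and only if it contains a smoothly
embedded closed surface, of genus at least two and positive self-intersection,
whose exterior is Stein.

More precisely, let $F\subset X$ be a smoothly embedded closed surface of genus
$g\ge2$ with $F\cdot F\ge 0$, and suppose that its exterior is Stein, or just
Liouville. Then either $X$ has a symplectic form for which $F$ is symplectic, or
$F\cdot F=0$ and $X$ is diffeomorphic to $\#^g S^1\times S^3$.
\end{thm}

\begin{thm}\label{main2}
Let $X=W_1\cup_Y W_2$ be a closed $4$-manifold, where $W_1$ and $W_2$ are both
Stein, or just convex domains, with the orientation of $X$. Suppose that $Y$ is
hyperbolic and fibers over the circle with fiber $F$ of genus $g$, and that
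\[
\bigl|c_1(W_1)[F]\bigr|=\bigl|c_1(W_2)[F]\bigr|=2g-2 .
\]
Then $X$ has a symplectic form for which the fibers of $Y$ are symplectic.
\end{thm}

\begin{rem}
Every closed $4$-manifold $X$ contains large Stein pieces. Akbulut and Matveyev
\cite{AM} split $X$ as $W_1\cup W_2$ with $W_1$ and $-W_2$ Stein, and Baykur
\cite{B} made the two contact structures agree. Akbulut and Karakurt \cite{AK},
extending \cite{ADK} and \cite{GK}, wrote $X$ as the union of a Stein domain and
a concave broken Lefschetz fibration or pencil. Their concave side is grown from
a neighborhood of a surface of positive or zero self-intersection. Since such
decompositions always exist, they do not detect symplectic structures.
Theorem~\ref{main1} says that the bare neighborhood of a positive surface can
serve as the second piece exactly when $X$ is symplectic. This gives a smooth
characterization of symplectic $4$-manifolds, to be set beside the one by
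Lefschetz pencils due to Donaldson \cite{D2} and Gompf \cite{GS}.

The ``only if'' part of Theorem~\ref{main1} is due to Donaldson \cite{D1} and
Giroux \cite{Gi2}. The converse is a standard gluing if one assumes that the
boundary carries the Boothby--Wang contact structure. For $F\cdot F>0$ we remove
this assumption by combining classification theorems of Giroux \cite{Gi1}, Honda
\cite{H}, Christian and Li \cite{CL}, and Lisi, Van Horn-Morris and Wendl
\cite{LVW}; the hard work in that case is theirs.

The case $F\cdot F=0$ and Theorem~\ref{main2} need a different gluing, since
there is no concave piece. The closest earlier work is by Mitsumatsu
\cite{M1,M2}. He made the ends of the Milnor fibers of simple elliptic and cusp
singularities cylindrical, and glued two such Milnor fibers along a torus
bundle. In \cite[\S7.1]{M1} he raised the question of which other convex ends can
be modified in this way. Theorem~\ref{flatten} carries his idea to fibers of
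higher genus, and Corollary~\ref{iff} settles the question for hyperbolic
boundaries, when the Chern class is to be preserved. Eliashberg \cite{E3} obtains
a similar boundary from any convex domain by attaching $2$-handles. We attach no
handles, so the smooth manifold does not change.
\end{rem}

The idea of the gluing is as follows. A form which is exact near the boundary
gives the closed fiber zero area, so we first add a small multiple of a form
representing $-c_1$. Far out along the end, we then let the contact planes relax
to the tangent planes of the fibers. This can be done symplectically, at the cost
of a large increase in volume. The resulting boundary is neither convex nor
concave, and two such boundaries fit together.

We fix notation for it. Let $\pi:Y\to \R/2\pi\Z$ be a fibration of a closed
$3$-manifold with connected fiber $F$ of genus $g\ge2$, and put $a=\pi^*d\theta$.
Orient the fibers so that a $2$-form $\Omega$ is positive on them exactly when
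$a\wedge\Omega>0$. Let $e_\pi\in H^2(Y;\R)$ be the Euler class of their tangent
planes, so that $e_\pi[F]=2-2g$. The fibration $-\pi$ of $-Y$ has the same
oriented fibers and the same Euler class, and its $1$-form is $-a$.

\begin{defn}
Let $\partial W=Y$, and let $\Omega$ be a closed $2$-form on $Y$ which is positive
on the fibers. A symplectic form on $W$ is \emph{flat of type} $(\pi,\Omega)$ if
it equals $\Omega+ds\wedge a$ on some collar $(-\eps,0]\times Y$.
\end{defn}

Such a boundary is also called cosymplectic or cylindrical. A flat form of type
$(\pi,\Omega)$ on $W_1$ and a flat form of type $(-\pi,\Omega)$ on $W_2$ glue to a
symplectic form on $W_1\cup_Y W_2$. Indeed, the second collar coordinate is
$s'=-s$, and $ds'\wedge(-a)=ds\wedge a$.

\section{Proof of the Main Theorems}

We give the proofs first and supply their ingredients in
Sections~\ref{near}--\ref{circle}. The central one is Theorem~\ref{flatten}. It
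concerns a contact structure $\xi_\pi$ close to the fibers of $\pi$, and says that
a convex domain with boundary $(Y,\xi_\pi)$ has a flat symplectic form of type
$(\pi,\Omega)$ for any fiberwise positive closed $\Omega$ representing $-e_\pi$.

We use three standard facts about a convex domain $W$. Its boundary contact
structure $\xi$ is tight \cite{E2}. The class $c_1(W)$ restricts to $e(\xi)$.
Replacing $(\omega,\lambda)$ by $(-\omega,-\lambda)$ gives another convex domain
with the same orientation, in which the coorientation of $\xi$ and the sign of
$c_1$ are reversed.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\pi$ be the fibration of $Y=\partial W_1$. After changing the signs of the
two symplectic forms if necessary, we have $c_1(W_i)[F]=2-2g$ for $i=1,2$. By
Proposition~\ref{recognize}(1), the contact structure on $\partial W_1=Y$ is
isotopic to $\xi_\pi$, and the one on $\partial W_2=-Y$ is isotopic to
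$\xi_{-\pi}$. Since $-e_\pi[F]>0$, Lemma~\ref{thurston} gives a closed
representative $\Omega$ of $-e_\pi$ which is positive on the fibers. By
Theorem~\ref{flatten}, $W_1$ and $W_2$ have flat symplectic forms of types
$(\pi,\Omega)$ and $(-\pi,\Omega)$. These glue to a symplectic form on $X$ whose
restriction to $Y$ is $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Suppose that $X$ is symplectic. After perturbing and scaling, $[\omega]$ is
integral. For large $k$ there is a connected symplectic surface $F$ dual to
$k[\omega]$ \cite{D1}, and it can be chosen with Stein exterior
\cite[Theorems 1 and 2]{Gi2}. We have $F\cdot F=k^2[\omega]^2>0$ and
$2g-2=k^2[\omega]^2-k\,c_1\cdot[\omega]$, so $g\ge2$ for large $k$.

The converse follows from the more precise statement, which we now prove. Let $N$
be a tubular neighborhood of $F$, let $W$ be the exterior, and let $\xi$ be the
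contact structure on the circle bundle $Y=\partial W=-\partial N$. Put
$n=F\cdot F\geq 0$. By Proposition~\ref{three} one of the following holds:
\begin{enumerate}
\item $n=0$ and $X\cong\#^gS^1\times S^3$;
\item $X$ is an $S^2$-bundle over $F$, with $F$ as a section;
\item $\xi$ is isotopic to a contact structure transverse to the circles.
\end{enumerate}
The first case is the stated exception. In the second we apply Thurston's
construction \cite{Th}. The class dual to $F$ is represented by a closed form
$\eta$ which is positive on the spheres. If $\sigma$ is the pullback of an area
form on $F$, then for small $\eps>0$ the form $\sigma+\eps\eta$ is symplectic and
positive on the section. In the third case with $n>0$ we apply
Proposition~\ref{cap}.

There remains the third case with $n=0$. Then $N=F\times D^2$ and
$Y=F\times S^1$. Let $\vartheta$ be the angle in $D^2$ and take $\pi=-\vartheta$.
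An isotopy makes $\xi$ transverse to the circles, so $e(\xi)[F]=\pm(2g-2)$, and
we arrange the sign to be negative. By Proposition~\ref{recognize}(2), $\xi$ is
isotopic to $\xi_\pi$. Let $\sigma$ be an area form on $F$ of total area $2g-2$.
Its pullback to $Y$ represents $-e_\pi$, so by Theorem~\ref{flatten} $W$ has a
flat symplectic form of type $(\pi,\sigma)$. The product form
$\sigma+d(\tfrac12|z|^2)\wedge d\vartheta$ on $N$ is flat of type
$(-\pi,\sigma)$. The two glue to a symplectic form on $X$ which restricts to
$\sigma$ on $F$.
\end{proof}

The known properties of symplectic manifolds \cite{D2,OS,Ta} now give the
following.

\begin{cor}
Let $F\subset X$ have genus $g\ge2$, nonnegative self-intersection and Stein
exterior, and suppose that $X\not\cong\#^gS^1\times S^3$. Then $F$ minimizes genus
in its homology class, and $X$ has a Lefschetz pencil with no folds. In
particular there is no such surface in a homology $4$-sphere, or in a manifold
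with $b_2^+>1$ whose Seiberg--Witten invariants vanish.
\end{cor}

\section{Contact Structures Near a Fibration}\label{near}

Eliashberg and Thurston \cite{ET} showed that the tangent planes to the fibers of
$\pi$ can be approximated by contact structures. Here we write down an
approximation in the form that we need. The first lemma is Thurston's patching
argument \cite{Th}.

\begin{lem}\label{thurston}
Let $\nu$ be a $2$-form on $Y$ with positive integral over every fiber. Then there
is a $1$-form $\gamma$ with $a\wedge(\nu+d\gamma)>0$. In particular, a class in
$H^2(Y;\R)$ which is positive on $[F]$ has a closed representative which is
positive on the fibers.
\end{lem}

\begin{proof}
On any one fiber, $\nu$ differs from an area form by an exact form. Extending a
primitive over $Y$, we get a $1$-form $\gamma'$ such that $\nu+d\gamma'$ is
positive on that fiber, and hence on all nearby fibers. Cover the circle by
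finitely many intervals on which such forms $\gamma_j$ exist, and take a
subordinate partition of unity $\rho_j$. Put
$\gamma=\sum(\rho_j\circ\pi)\gamma_j$. On each fiber, $\nu+d\gamma$ restricts to
the convex combination $\sum\rho_j(\nu+d\gamma_j)$, which is positive.
\end{proof}

\begin{lem}\label{forms}
There are $1$-forms $\beta$ and $\gamma$ on $Y$ such that
\begin{equation}\label{bg}
a\wedge d\beta=0,\qquad \beta\wedge d\beta+a\wedge d\gamma>0 .
\end{equation}
\end{lem}

\begin{proof}
The first cohomology groups of the fibers form a symplectic vector bundle over the
circle. It is trivial because $\mathrm{Sp}(2g,\R)$ is connected, so it has two
sections whose pairing is identically $1$. Represent them on each fiber by
harmonic forms for a metric on $Y$, and extend these by zero on the normal
direction. This gives $1$-forms $\mu_1,\mu_2$ on $Y$ with $a\wedge d\mu_i=0$ and
$\int\mu_1\wedge\mu_2=1$ over every fiber. For an integer $m>0$ put
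\[
\beta=\cos(m\theta)\,\mu_1-\sin(m\theta)\,\mu_2 ,
\]
where we write $\theta$ for $\theta\circ\pi$. Then $a\wedge d\beta=0$, and
\[
\beta\wedge d\beta=m\,a\wedge\mu_1\wedge\mu_2
+\beta\wedge\bigl(\cos(m\theta)\,d\mu_1-\sin(m\theta)\,d\mu_2\bigr).
\]
The last term is bounded independently of $m$. Write
$\beta\wedge d\beta=a\wedge\nu$. The integral of $\nu$ over each fiber is
$m+O(1)$, so it is positive for large $m$. Lemma~\ref{thurston} now provides
$\gamma$.
\end{proof}

Fix such $\beta$ and $\gamma$, and put
\[
\alpha_\delta=a+\delta\beta+\delta^2\gamma .
\]
Since $da=0$ and $a\wedge d\beta=0$, we have
\[
\alpha_\delta\wedge d\alpha_\delta
=\delta^2(\beta\wedge d\beta+a\wedge d\gamma)+O(\delta^3).
\]
So $\alpha_\delta$ is a contact form for all small $\delta>0$. By Gray's theorem
the contact structures $\ker\alpha_\delta$ are isotopic to each other, and we
denote any of them by $\xi_\pi$. They converge to $\ker a$ as $\delta\to0$. Hence
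$e(\xi_\pi)=e_\pi$, and $\xi_\pi$ is tight by \cite{ET}.

\begin{prop}\label{recognize}
Let $\xi$ be a contact structure on $Y$ with $e(\xi)[F]=2-2g$. Then $\xi$ is
isotopic to $\xi_\pi$ in each of the following cases:
\begin{enumerate}
\item $Y$ is hyperbolic and $\xi$ is tight;
\item $Y=F\times S^1$ and $\xi$ is transverse to the circles.
\end{enumerate}
\end{prop}

\begin{proof}
In the first case the monodromy is pseudo-Anosov. Honda, Kazez and Mati\'c
\cite{HKM} proved that there is then exactly one isotopy class of tight contact
structures with $e(\xi)[F]=2-2g$. In the second case $\ker\alpha_\delta$ is also
transverse to the circles for small $\delta$. By Theorem~\ref{GH}(i) below the two
plane fields are isotopic. The isotopy respects coorientations, because the Euler
classes have the same nonzero value on $F$.
\end{proof}

\begin{rem}
By a theorem of Vogel \cite{V}, every contact structure sufficiently $C^0$-close
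to $\ker a$ is isotopic to $\xi_\pi$, whatever the monodromy. The proof of
Theorem~\ref{main2} therefore applies to any surface bundle with $g\ge2$, provided
that the two boundary contact structures are the ones approximating the
fibration.
\end{rem}

\section{Flattening a Convex Boundary}\label{flat}

This section contains the collar construction. For torus fibers one can take
$\gamma=0$ in Lemma~\ref{forms}. For $g\ge2$ this is impossible, since
\eqref{bg} would then make $\beta$ nowhere zero on the fibers. The term
$a\wedge d\gamma$ takes both signs, and the main step below is to make its
coefficient small.

\begin{prop}\label{collar}
Let $\Omega$ be a closed $2$-form on $Y$ with $a\wedge\Omega>0$. For every
sufficiently small $\delta>0$ and every $T$ sufficiently large in terms of
$\delta$, there is a symplectic form on $[T,\infty)\times Y$ which equals
\[
\Omega+d(t\alpha_\delta)\ \text{ for }t\le T+1,\qquad
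\Omega+K\,dt\wedge a\ \text{ for large }t,
\]
where $K>0$ is a constant.
\end{prop}

\begin{proof}
We look for a form
\[
\omega=\Omega+d\bigl(p(t)\,a+q(t)\,\beta+r(t)\,\gamma\bigr).
\]
It is closed, and $\omega^2=2\,dt\wedge\Theta$, where
\[
\Theta=(\dot p\,a+\dot q\,\beta+\dot r\,\gamma)\wedge
(\Omega+q\,d\beta+r\,d\gamma).
\]
We need $\Theta>0$. Using $a\wedge d\beta=0$ we expand
\begin{equation}\label{theta}
\begin{aligned}
\Theta={}&\dot p\,a\wedge\Omega
+\bigl(\dot p\,r\;a\wedge d\gamma+q\dot q\;\beta\wedge d\beta\bigr)\\
&+\dot q\,\beta\wedge(\Omega+r\,d\gamma)
+\dot r\,\gamma\wedge(\Omega+q\,d\beta+r\,d\gamma).
\end{aligned}
\end{equation}
Fix a volume form on $Y$ and regard $3$-forms as functions. Choose positive
constants $\kappa$, $C$, $c$, $r_1$ such that
\begin{itemize}
\item $\beta\wedge d\beta+a\wedge d\gamma\ge\kappa$;
\item each of $\beta\wedge\Omega$, $\beta\wedge d\gamma$, $\gamma\wedge\Omega$,
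$\gamma\wedge d\beta$, $\gamma\wedge d\gamma$ has absolute value at most $C$;
\item $a\wedge(\Omega+r\,d\gamma)\ge c$ for all $r\in[0,r_1]$.
\end{itemize}
Take $0<\delta\le\min\{1,\kappa/(6C)\}$ and $T>4C/(\kappa\delta)$.

\smallskip
\emph{Step 1: lowering $r$ to $r_1$.} For $T_1$ large enough there is a smooth
positive function $r$ on $[T,T_1+1]$ with
\[
r=\delta^2t\ \text{ on }[T,T+1],\qquad |\dot r|\le\delta^2,\qquad
r=r_1\ \text{ on }[T_1,T_1+1].
\]
Note that $r\le\delta^2t$ throughout. On the same interval put $q=\delta t$, and
define $p$ by
\[
p(T)=T,\qquad \dot p=\delta^2t/r .
\]
On $[T,T+1]$ we have $p=t$, so $\omega=\Omega+d(t\alpha_\delta)$ there.

The first term of \eqref{theta} is positive. Since
$\dot p\,r=q\dot q=\delta^2t$, the second term equals
$\delta^2t\,(a\wedge d\gamma+\beta\wedge d\beta)$, which is at least
$\kappa\delta^2t$. The absolute values of the last two terms add up to at most
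\[
C\delta(1+\delta^2t)+C\delta^2(1+\delta t+\delta^2t)\le 2C\delta+3C\delta^3t .
\]
By the choice of $\delta$ and $T$,
\[
\Theta>(\kappa-3C\delta)\,\delta^2t-2C\delta
\ge\tfrac12\kappa\delta^2t-2C\delta>0 .
\]

\smallskip
\emph{Step 2: removing $q$ and $r$.} Extend $q$ and $r$ smoothly past $T_1+1$, so
that $0\le r\le r_1$ for $t\geq T_1$ and both vanish for $t\ge T_1+2$. The
expression \eqref{theta} is affine in $\dot p$ and does not involve $p$. The
coefficient of $\dot p$ is $a\wedge(\Omega+r\,d\gamma)$, which is at least $c$ for
$t\ge T_1$. The terms not involving $\dot p$ are bounded on
$[T_1,\infty)\times Y$. So there is a constant $K$, larger than all values of
$\dot p$ in Step~1, such that $\dot p=K$ makes $\Theta>0$ for $t\ge T_1+1$.

On $[T_1,T_1+1]$ we increase $\dot p$ smoothly from the function of Step~1 to the
constant $K$. This only increases $\Theta$. We keep $\dot p=K$ afterwards. Then
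$\Theta>0$ everywhere, and $\omega=\Omega+K\,dt\wedge a$ for $t\ge T_1+2$.
\end{proof}

\begin{thm}\label{flatten}
Let $(W,\omega)$ be a convex domain whose boundary contact structure is isotopic
to $\xi_\pi$. Let $\Omega$ be a closed $2$-form on $Y=\partial W$, positive on the
fibers, whose class extends over $W$. For example, $\Omega$ may be any fiberwise
positive representative of $-e_\pi$. Then $W$ has a flat symplectic form of type
$(\pi,\Omega)$ with the same first Chern class as $\omega$.
\end{thm}

\begin{proof}
The class $-e_\pi$ extends over $W$ because it is the restriction of $-c_1(W)$.

Choose $\delta$ so small that Proposition~\ref{collar} applies and
$\ker\alpha_\delta$ represents $\xi_\pi$. Extend the isotopy of contact structures
over a collar of $W$, so that $\lambda|_Y=f\alpha_\delta$ for some function
$f>0$. Attach to $W$ the part $\{t\ge f\}$ of the symplectization
$\bigl((0,\infty)\times Y,\,d(t\alpha_\delta)\bigr)$. Call the result
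$(\widehat W,\omega)$, and fix $t_0>\max f+1$.

There is a closed $2$-form $\eta$ on $\widehat W$ which equals $\Omega$ on
$[t_0,\infty)\times Y$. To find it, take any closed form extending the class of
$\Omega$. On $[t_0-1,\infty)\times Y$ it differs from $\Omega$ by an exact form,
and we subtract the differential of a cutoff of the primitive.

Let $W_0$ be the compact manifold $\widehat W\setminus\bigl((t_0,\infty)\times
Y\bigr)$. For all large $R$ the forms $R\omega+u\eta$, $0\le u\le1$, are
symplectic on $W_0$. On the end, in the coordinate $\tau=Rt$, we have
\[
R\omega+\eta=\Omega+d(\tau\alpha_\delta),\qquad \tau\ge Rt_0 .
\]
Take $R$ so large that Proposition~\ref{collar} applies with $T=Rt_0$, and replace
the form on the end by the one given there. This produces a symplectic form on
$\widehat W$ which equals $\Omega+ds\wedge a$ for large $s=K\tau$. Cut off at such
a level. The result is $W$ with a collar attached, and it is flat of type
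$(\pi,\Omega)$. It retracts onto $W_0$, where the new form is joined to $\omega$
through symplectic forms. So the Chern class is unchanged.
\end{proof}

\section{Circle Bundles}\label{circle}

We now collect what is known about the boundary of a surface exterior. Let $D_e$
be the disk bundle of Euler number $e$ over a closed surface $F$ of genus
$g\ge2$, and let $Y_e=\partial D_e$. If $F\subset X$ has self-intersection $n$,
the boundary of its exterior is $Y_{-n}$. So we only need $e\le0$.

\begin{thm}[Giroux {\cite[\S\S2--4]{Gi1}}, Honda {\cite{H}}]\label{GH}
For $e\le0$, every tight contact structure on $Y_e$ is isotopic to one of the
following.
\begin{enumerate}
\item[(i)] A structure transverse to the circles. Any two of these are isotopic
as plane fields.
\item[(ii)] An $S^1$-invariant structure which is tangent to the circles exactly
over a nonempty multicurve $\Gamma\subset F$.
\item[(iii)] A virtually overtwisted structure. Each of these has twisting number
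$-1$ and is the boundary of a Stein structure on $D_e$.
\end{enumerate}
\end{thm}

The fillings of the last two types are classified. Part (b) below rests on the
splitting theorem of Christian and Menke \cite{CM}.

\begin{thm}\label{fillings}
\begin{enumerate}
\item[(a)] \textup{(Lisi, Van Horn-Morris, Wendl \cite[\S1.6]{LVW})} If an
invariant structure as in \textup{(ii)} has a Liouville filling, then $e\ge0$ and
$\Gamma$ cuts $F$ into two copies of a connected surface $\Sigma$. The filling is
diffeomorphic to a Lefschetz fibration over $\Sigma$ with annulus fibers and $e$
critical points, which is trivial along the boundaries of the fibers.
\item[(b)] \textup{(Christian, Li \cite{CL})} A virtually overtwisted structure on
$Y_e$ with negative twisting number has a unique Liouville filling. In
particular, any two such fillings are diffeomorphic.
\end{enumerate}
\end{thm}

\begin{prop}\label{three}
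Let $F\subset X$ have genus $g\ge2$ and self-intersection $n\ge0$. Suppose that
its exterior $W$ is Liouville, with boundary contact structure $\xi$. Then $\xi$
is of type \textup{(i)}, or $X$ is an $S^2$-bundle over $F$ with $F$ as a section,
or $n=0$ and $X\cong\#^gS^1\times S^3$.
\end{prop}

\begin{proof}
By Waldhausen \cite{W}, a diffeomorphism between circle bundles over closed
surfaces of genus at least two is isotopic to one taking circles to circles.
Since $\mathrm{Diff}(S^1)$ deformation retracts to $O(2)$, we may take it to be
linear on the circles. It then extends over the associated disk bundles.

The structure $\xi$ is tight, so Theorem~\ref{GH} applies with $e=-n$. If $\xi$
is of type (iii), then $W\cong D_{-n}$ by Theorem~\ref{fillings}(b). Hence $X$ is
the union of two disk bundles along a linear bundle map. This is an $S^2$-bundle,
and $F$ is a section.

If $\xi$ is of type (ii), Theorem~\ref{fillings}(a) gives $n=0$ and shows that $W$
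is an annulus bundle over $\Sigma$ whose monodromy preserves each boundary circle.
The structure group reduces to $S^1$, and $\Sigma$ has nonempty boundary, so the
bundle is smoothly trivial. Thus $W\cong H\times S^1$, where $H=\Sigma\times I$ is
a handlebody of genus $g$. By the first paragraph,
\[
X\cong(H\times S^1)\cup(\partial H\times D^2)=\partial(H\times D^2)
\cong\#^gS^1\times S^3 .\qedhere
\]
\end{proof}

For $n>0$, a structure of type (i) is capped off by the usual concave disk bundle.

\begin{prop}\label{cap}
In the situation of Proposition~\ref{three}, suppose that $n>0$ and that $\xi$ is
of type \textup{(i)}. Then $X$ has a symplectic form for which $F$ is symplectic.
\end{prop}

\begin{proof}
Let $N$ be the unit normal disk bundle of $F$, with radial function $\rho$. Choose
an area form $\sigma$ on $F$ of total area $n$. Since $N$ has Euler number $n$,
there is an invariant $1$-form $\alpha$ on $\partial N$ with $d\alpha=\sigma$ and
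integral $-1$ over each circle. It is a contact form on $Y=-\partial N$, and its
kernel is transverse to the circles. The form
\[
d\bigl((1-\rho^2)\alpha\bigr)=(1-\rho^2)\,\sigma-2\rho\,d\rho\wedge\alpha
\]
extends smoothly over $F$, restricts to $\sigma$ there, and is symplectic on the
interior of $N$. In the coordinate $t=1-\rho^2$, the complement of $F$ in the
interior of $N$ is $\bigl((0,1)\times Y,\,d(t\alpha)\bigr)$.

By Theorem~\ref{GH}(i), $\xi$ is isotopic to $\ker\alpha$ as a plane field. After
an isotopy of $W$, and after multiplying $\lambda$ by a nonzero constant, we have
$\lambda|_Y=f\alpha$ with $0<f<1$. Then $W$ glues symplectically to
$\{t\ge f\}\cup F$ along the graph of $f$. The resulting pair is diffeomorphic to
$(X,F)$.
\end{proof}

\section{Examples and Limitations}

Theorem~\ref{flatten} has a converse, which gives an exact criterion when the
boundary is hyperbolic.

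\begin{cor}\label{iff}
Let $(W,\omega)$ be a convex domain with hyperbolic boundary $Y$. The following are
equivalent.
\begin{enumerate}
\item $W\cup\bigl([0,\infty)\times Y\bigr)$ has a symplectic form with first Chern
class $c_1(\omega)$ which is translation invariant outside a compact set.
\item $Y$ fibers over the circle with a fiber $F$ such that
$|c_1(\omega)[F]|=-\chi(F)$.
\end{enumerate}
\end{cor}

\begin{proof}
Assume (2), and orient $F$ so that $c_1(\omega)[F]=\chi(F)$.
Proposition~\ref{recognize}(1) and Theorem~\ref{flatten} give a flat form, which
extends invariantly over the end.

Assume (1). An invariant symplectic form can be written as $\Omega+ds\wedge b$,
where $\Omega$ and $b$ are closed forms on $Y$ with $b\wedge\Omega>0$. As in
Tischler's theorem \cite{Ti}, we approximate $b$ by a closed form with rational
periods. This gives a fibration on whose fibers $\Omega$ is positive. A component
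$F$ of a fiber is a symplectic surface with trivial normal bundle, so
$c_1(\omega)[F]=\chi(F)$.
\end{proof}

\begin{exam}
Let $K$ be a fibered knot of genus $g$ with hyperbolic $0$-surgery and a Legendrian
representative with $tb=2g-1$. The $(-2,3,7)$ pretzel knot is an example, with
$g=5$. This representative has rotation number zero. Stabilizing it $2g-2$ times
with the same sign gives $tb=1$ and rotation number $\pm(2g-2)$. By \cite{E1,G} the
trace of $0$-surgery on $K$ is then a Stein domain satisfying condition (2).
\end{exam}

\begin{exam}
The manifold $F\times D^2$ has a Stein structure with $c_1[F]=2-2g$ \cite{G}. So
the exterior of a section of $F\times S^2$ is Stein, which illustrates the first
alternative of Theorem~\ref{main1} with $F\cdot F=0$. The exception also occurs.
If $H=\Sigma\times I$ is a handlebody of genus $g$, the exterior of
$\partial H\times\{0\}$ in $\partial(H\times D^2)=\#^gS^1\times S^3$ is the product
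of $\Sigma$ and an annulus, which is Stein with $c_1=0$. Thus
$\#^gS^1\times S^3$ is the union of two Stein domains along $F\times S^1$, with
their orientations agreeing, and it is not symplectic. Some condition on the
contact structures is therefore needed in order to glue along a surface bundle.
\end{exam}

\begin{rem}
We have not settled the case $F\cdot F<0$. The neighborhood of $F$ then has no
concave symplectic structure, and its boundary does not fiber over the circle, so
neither of our gluings applies. We do not know whether a closed $4$-manifold with
$b_2^+>1$ must be symplectic if it contains a surface of negative
self-intersection with Stein exterior.
\end{rem}

\end{document}
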